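\documentclass{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\Ch}{\mathcal{C}}
\newcommand*{\En}{\mathcal{E}}
\newcommand*{\Prob}{\operatorname{Prob}}
\newcommand*{\dist}{\operatorname{dist}}
\newcommand*{\sep}{\operatorname{sep}}
\newcommand*{\Var}{\operatorname{Var}}
\newcommand*{\GL}{\operatorname{GL}}
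\newcommand*{\PGL}{\operatorname{PGL}}
\newcommand*{\SL}{\operatorname{SL}}

\title{Fixed point theorems from high-dimensional expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By \.Zuk's criterion, a group acting geometrically on a $2$-complex with expanding links fixes a point in every tree on which it acts. We prove an analogue in all dimensions. Let $X$ be a $d$-dimensional spectral expander, partite or two-sided, whose link eigenvalues are at most a fixed inverse power of the logarithm of its degree. We show that a group acting geometrically on $X$ has a fixed point in every complete CAT(0) space of dimension less than $d$, and that a finite $X$ is an expander with respect to all complete CAT(0) spaces of dimension at most $d$. If the link eigenvalues are merely smaller than a constant depending on $d$, then every linear representation of the group of dimension at most $d$, over any field, has finite image. All three dimension bounds are optimal. The fixed point theorem applies to all finite index subgroups of $d$-spherical Kac--Moody--Steinberg groups over large fields.
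\end{abstract}

\section{Introduction}

A simplicial complex is a spectral high-dimensional expander (HDX) if its links are good expander graphs. Bounded degree families were obtained from Bruhat--Tits buildings by Lubotzky, Samuels and Vishne \cite{LSV}, and from coset complexes by Kaufman and Oppenheim \cite{KO} and by O'Donnell and Pratt \cite{OP}. Grave de Peralta and Valentiner-Branth \cite{GVB} showed that Kac--Moody--Steinberg groups (KMS groups) are a general source of such coset complexes. Each of these families consists of quotients of one complex on which an infinite group acts. This leads to the converse question: what does $d$-dimensional expansion force on the group?

For $d=2$ there is a classical answer. The group has Kazhdan's property (T) \cite{Zuk,BSw}, so it has a fixed point in every Hilbert space and in every tree. For larger $d$, Garland's method \cite{Garland,BSw} gives the vanishing of unitary cohomology in positive degrees below $d$. This is a linear statement. The nonlinear versions of \.Zuk's criterion due to Wang \cite{Wang}, Gromov \cite{Gromov03} and Izeki and Nayatani \cite{IN} use only the $2$-skeleton. They therefore cannot apply to all two-dimensional CAT(0) targets, because a lattice in $\PGL_3(\mathbb{Q}_p)$ acts on its building without a fixed point.

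The natural higher analogue of the fixed point property for trees is Farb's property $\mathrm{FA}_n$, which asks for a fixed point in every CAT(0) complex of dimension $n$ \cite{Farb}. It is usually proved by applying Helly's theorem to the fixed sets of finite or nilpotent subgroups. Such an argument does not pass to subgroups of finite index: a hyperbolic triangle group has $\mathrm{FA}_1$, and its surface subgroups do not. It also says nothing about the fundamental group of a complex without symmetries. Even for cocompact lattices in simple Lie groups, $\mathrm{FA}_n$ with $n>1$ was obtained only recently \cite{FL,BBBS}, by methods that use the ambient Lie group.

We show that the spectra of the links suffice. The definitions are in Section~\ref{sec:prelim}. The degree of a complex is the largest number of maximal faces containing a vertex, and all actions on metric spaces are by isometries.

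\begin{maintheorem}\label{thm:A}
For every $d\ge 2$ there is a constant $c=c(d)$ with the following property. Let $X$ be a $d$-dimensional $\lambda$-HDX, partite or two-sided, of degree at most $\Delta$, where $\Delta\ge 8$ and
\[ \lambda\le(\log\Delta)^{-c}. \]
\begin{enumerate}
\item If a group $\Gamma$ acts geometrically on $X$, then every action of $\Gamma$ on a complete CAT(0) space of dimension at most $d-1$ has a fixed point.
\item If $X$ is finite and $Y$ is a complete CAT(0) space of dimension at most $d$, then every map $f\colon X(0)\to Y$ satisfies
\[ \EE_{u,v\in X(0)}\, d_Y(f(u),f(v))^2\;\le\;(\log\Delta)^{c}\;\EE_{\{u,v\}\in X(1)}\, d_Y(f(u),f(v))^2 , \]
where $u$ and $v$ are independent on the left.
\end{enumerate}
Neither bound on the dimension of the target can be increased.
\end{maintheorem}

Applied to a universal cover, the first part concerns the fundamental group of a finite HDX. The target need not be a complex or locally compact, and the action need not be semisimple. The hypothesis on $\lambda$ allows the degree to be exponential in a power of $1/\lambda$. In the constructions above over a field with $q$ elements, $\lambda=O(q^{-1/2})$ and $\Delta$ is polynomial in $q$, so the hypothesis holds for all large $q$.

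When the target is the building of $\PGL_d$, the dependence on the degree disappears. This bounds from below the size of the matrices from which an HDX group can be built.

\begin{maintheorem}\label{thm:B}
For every $d\ge2$ there is $\lambda_d>0$ with the following property. Let $\Gamma$ act geometrically on a $d$-dimensional $\lambda_d$-HDX, partite or two-sided, of any degree. Then there is $M<\infty$ such that, for every field $F$, every homomorphism from $\Gamma$ to $\GL_d(F)$ or $\PGL_d(F)$ has image of order at most $M$.
\end{maintheorem}

The KMS group of type $\tilde A_d$ has infinite image in $\SL_{d+1}(\F_q[t])$ \cite[Section 5]{GVB}, so this is optimal too. We prove Theorem~\ref{thm:A} for chamber systems, which gives the following for KMS groups of arbitrary rank.

\begin{maincorollary}\label{cor:C}
Let $A$ be a $d$-spherical generalized Cartan matrix of rank $n>d\ge 2$, and let $q$ be large in terms of $n$. Then every finite index subgroup of the KMS group $\mathcal{U}_A(\F_q)$ has a fixed point whenever it acts on a complete CAT(0) space of dimension less than $d$. If $n=d+1$ and $A$ is not spherical, then the complexes of \cite[Theorem 4.3]{GVB} are expanders with respect to all complete CAT(0) spaces of dimension at most $d$, with a constant depending only on $d$ and $q$.
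\end{maincorollary}

Here is the idea of the proof. An equivariant map to $Y$ sends each chamber to a $d$-simplex in a space of smaller dimension. By the Knaster--Kuratowski--Mazurkiewicz (KKM) lemma, the images of its $d+1$ facets have a common point. In the setting of Helly's theorem this point is already fixed. In general it varies with the chamber. Over the chambers of one panel, however, it stays in the image of one facet, so up to a small error it takes only a few values, however large the panel is. Expansion of the links shows that this property survives averaging, and that the averaging operators almost commute on families that have it. Averaging once over each type of panel then gives an almost invariant family of measures. Its barycentres form a map with half the energy, and we iterate.

Section~\ref{sec:prelim} collects the notions we need. Section~\ref{sec:tight} contains the averaging argument, which makes no assumption on the dimension of the target. The main theorem is stated and proved in Section~\ref{sec:main}, where Theorem~\ref{thm:A} and Corollary~\ref{cor:C} are deduced from it. Theorem~\ref{thm:B} is proved in Section~\ref{sec:linear}. Section~\ref{sec:comparison} shows that the dimension bounds are sharp, compares the results with earlier work and lists what we leave open.

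\section{Preliminaries}\label{sec:prelim}

\subsection{High-dimensional expanders}

Let $X$ be a pure simplicial complex of dimension $d\ge2$, possibly infinite, with a positive weight on each maximal face. We always assume that its degree is finite. The link of a $(d-2)$-face is then a finite weighted graph.

\begin{definition}
Let $0\le\lambda<1$, and suppose that $X$ and the links of all its faces of dimension at most $d-2$ are connected. Consider the random walks on the links of the $(d-2)$-faces.
\begin{enumerate}[label=(\roman*)]
\item $X$ is a \emph{partite $\lambda$-HDX} if it is $(d+1)$-partite and each of these walks has second largest eigenvalue at most $\lambda$.
\item $X$ is a \emph{two-sided $\lambda$-HDX} if all eigenvalues of these walks other than $1$ lie in $[-\lambda,\lambda]$.
\end{enumerate}
\end{definition}

An action on $X$ is \emph{geometric} if it preserves the weights and has finite stabilizers and finitely many orbits on the maximal faces. The universal cover of a finite HDX has the same links, and the fundamental group acts geometrically on it. If $X$ is finite, a random vertex or edge is obtained by choosing a maximal face with probability proportional to its weight, and then a uniform vertex or edge of that face.

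\subsection{Chamber systems}

A \emph{weighted chamber system} over a finite set $I$ is a set $\Ch$ with a function $w\colon\Ch\to(0,\infty)$ and an equivalence relation $\sim_l$ for each $l\in I$. For $J\subseteq I$, the classes of the equivalence relation generated by the $\sim_l$ with $l\in J$ are the \emph{$J$-residues}, and their \emph{rank} is $|J|$. The $\{l\}$-residues are the \emph{$l$-panels}. The system is \emph{connected} if it has only one $I$-residue.

A finite residue $R$ carries the probability measure proportional to $w$. We write $E_R$ for the mean, $\|\cdot\|_R$ for the $L^2$-norm and $\Var_R$ for the variance on $R$. If all $J$-residues are finite, $E_J$ is the operator that averages over each of them. We abbreviate $E_{\{l\}}$ and $E_{\{a,b\}}$ to $E_l$ and $E_{ab}$.

\begin{definition}
The system $\Ch$ is \emph{$\lambda$-orthogonal} if, for all $a\ne b$, every $\{a,b\}$-residue $R$ is finite and $E_aE_b-E_R$ has norm at most $\lambda$ on $L^2(R)$.
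\end{definition}

A group $\Gamma$ acts \emph{geometrically} on $\Ch$ if it preserves $w$ and each $\sim_l$, and has finite stabilizers and finitely many orbits. For a $\Gamma$-invariant function $\varphi$ we put
\[ \EE\varphi=\frac1V\sum_{C\in\Gamma\backslash\Ch}\frac{w(C)}{|\Gamma_C|}\,\varphi(C),\qquad \|\varphi\|=(\EE\varphi^2)^{1/2}, \]
where $V$ is chosen so that $\EE 1=1$. If the $J$-residues are finite, the sum equals $\sum_R|\Gamma_R|^{-1}\sum_{C\in R}w(C)\varphi(C)$, where $R$ runs over the orbits of $J$-residues. Hence
\begin{equation}\label{eq:transport}
\EE(E_J\varphi)=\EE\varphi\qquad\text{and}\qquad\|E_J\varphi\|\le\|\varphi\|.
\end{equation}

\begin{lemma}\label{lem:dictionary}
A $d$-dimensional $\lambda$-HDX $X$ of degree at most $\Delta$, partite or two-sided, gives a connected $\lambda$-orthogonal chamber system over $\{0,\dots,d\}$ whose residues of rank at most $d$ have at most $d!\,\Delta$ chambers. If $\Gamma$ acts geometrically on $X$, then a subgroup of finite index acts geometrically on this system.
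\end{lemma}

\begin{proof}
The chambers are the maximal faces written as tuples $(x_0,\dots,x_d)$. In the partite case $x_l$ is required to have type $l$. In the two-sided case all orderings are allowed. Two chambers are $l$-equivalent if they agree outside position $l$.

An $\{a,b\}$-residue is the edge set of a connected bipartite graph. This graph is the link of a $(d-2)$-face in the partite case, and the bipartite double cover of such a link in the two-sided case. In both cases its nontrivial singular values are at most $\lambda$, which is $\lambda$-orthogonality.

Since $X$ and its links are connected, any two maximal faces are joined by a gallery. In the two-sided case an $\{a,b\}$-residue is also closed under exchanging positions $a$ and $b$. So the system is connected. A residue of rank at most $d$ has a constant coordinate, which gives the bound on its size. Finally, in the partite case an automorphism permutes the types, and we pass to the subgroup preserving them.
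\end{proof}

The next lemma is a standard estimate for almost orthogonal projections; compare \cite{DJ,EJ,Kassabov}.

\begin{lemma}\label{lem:gap}
Let $R$ be a finite $J$-residue of a $\lambda$-orthogonal system, with $(|J|-1)\lambda\le\frac12$. Then every $\varphi\colon R\to\R$ satisfies
\[ \Var_R\varphi\le 2\sum_{l\in J}\|\varphi-E_l\varphi\|_R^2 . \]
\end{lemma}

\begin{proof}
Put $Q_l=1-E_l$ and $L=\sum_{l\in J}Q_l$. On the kernel of $E_{ab}$ we have $\|E_a+E_b\|\le1+\lambda$. So the nonzero eigenvalues of $Q_a+Q_b$ are at least $1-\lambda$, and therefore $Q_aQ_b+Q_bQ_a\ge-\lambda(Q_a+Q_b)$. Summing over pairs gives $L^2\ge(1-(|J|-1)\lambda)L\ge L/2$. The kernel of $L$ consists of the constants, and the claim follows.
\end{proof}

\subsection{Barycentres and dimension}

For a metric space $Y$, let $\Prob(Y)$ be the set of finitely supported probability measures, with the Kantorovich ($L^1$-Wasserstein) metric $W$. We identify a point with its Dirac measure, so that $W(y,\mu)=\int d_Y(y,z)\,d\mu(z)$. The function $W$ is jointly convex. Moving the surplus mass through a point $o$ gives
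\begin{equation}\label{eq:star}
W(\mu,\mu')\le\sum_z d_Y(z,o)\,|\mu(z)-\mu'(z)|\qquad\text{for every }o\in Y.
\end{equation}

\begin{definition}
A \emph{barycentric $\Gamma$-space} is a nonempty complete metric space $Y$ with an action of $\Gamma$ and an equivariant $1$-Lipschitz map $\beta\colon\Prob(Y)\to Y$ such that $\beta(y)=y$ for all $y\in Y$. The \emph{dimension} of a metric space is the supremum of the covering dimensions of its compact subsets.
\end{definition}

A complete CAT(0) space is barycentric for every action, with $\beta(\mu)$ the minimizer of $\int d_Y(\cdot,z)^2d\mu(z)$ \cite[Theorem 6.3]{Sturm}. Complete Busemann spaces are barycentric as well \cite{Navas,Descombes}. By a theorem of Kleiner \cite[Theorem A]{Kleiner}, the dimension of a complete CAT($\kappa$) space equals its geometric dimension. In particular, the spaces of directions of a complete CAT(0) space of dimension at most $d$ have dimension at most $d-1$.

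The dimension enters only through the following form of the KKM lemma. Let $\Sigma_J$ be the simplex of probability vectors $t=(t_i)_{i\in J}$, and let $\partial_l\Sigma_J$ be its facet $\{t_l=0\}$.

\begin{lemma}\label{lem:KKM}
If $\phi$ is a continuous map from $\Sigma_J$ to a metric space of dimension at most $|J|-2$, then $\bigcap_{l\in J}\phi(\partial_l\Sigma_J)\ne\varnothing$.
\end{lemma}

\begin{proof}
Otherwise the open sets $Z\setminus\phi(\partial_l\Sigma_J)$ cover the compact space $Z=\phi(\Sigma_J)$. Since $Z$ has covering dimension at most $|J|-2$, they can be shrunk to a closed cover $(V_l)_{l\in J}$ with $\bigcap_lV_l=\varnothing$. The closed sets $\phi^{-1}(V_l)$ cover $\Sigma_J$, and the $l$-th one misses $\partial_l\Sigma_J$. By the KKM lemma they have a common point, a contradiction.
\end{proof}

\subsection{Random partitions}

Let $\sep_N(Y)$ be the least $\alpha$ with the following property. For every $Z\subseteq Y$ with $|Z|\le N$ and every $\rho>0$, there is a random partition of $Z$ into cells of diameter at most $\rho$ that separates any two points $y,y'$ with probability at most $\alpha\, d_Y(y,y')/\rho$. By a theorem of Bartal \cite{Bartal} (see also \cite{CKR}), there is an absolute constant $C_0$ such that
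\begin{equation}\label{eq:Bartal}
\sep_N(Y)\le C_0\log N\qquad\text{for all metric spaces $Y$ and all $N\ge2$.}
\end{equation}
We need a version in which the cells grow with the distance from a base point.

\begin{lemma}\label{lem:partition}
Let $Z\subseteq Y$ be finite, let $\alpha\ge\max\{1,\sep_{|Z|}(Y)\}$, and let $o\in Y$ and $0<\eta\le1$. There is a random partition of $Z$ in which the cell of each $y$ has diameter at most $\eta\,d_Y(y,o)$, and
\[ d_Y(y,o)\cdot\mathbb{P}(y\text{ and }y'\text{ are separated})\le\frac{5\alpha}{\eta}\,d_Y(y,y')\qquad(y,y'\in Z). \]
\end{lemma}

\begin{proof}
Choose $\theta\in[0,1)$ uniformly. Divide $Z\setminus\{o\}$ into the shells $\{e^{k-\theta}\le d_Y(\cdot,o)<e^{k+1-\theta}\}$, $k\in\mathbb{Z}$, and partition the $k$-th shell randomly at scale $\eta e^{k-\theta}$. If $o\in Z$, it forms a cell by itself. The bound on the diameters holds by construction.

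Let $y\neq y'$, put $\delta=d_Y(y,y')$, and let $r$ be the larger of $d_Y(y,o)$ and $d_Y(y',o)$. If $\delta\ge r/2$, the inequality is trivial. Otherwise both distances exceed $r/2$, so the points lie in different shells with probability at most $2\delta/r$. A shell containing both is partitioned at scale at least $\eta r/e$. The probability of separation is thus at most $(2+e\alpha/\eta)\delta/r\le5\alpha\delta/(\eta r)$.
\end{proof}

\section{Tight families of measures}\label{sec:tight}

A \emph{family} is a map $\nu$ from chambers to $\Prob(Y)$. In particular every map to $Y$ is a family. The operators $E_J$ act on families by averaging the measures; no barycentre is taken. For $\mu\in\Prob(Y)$ and a real number $K\ge1$, set
\[ t_K(\mu)=\inf\Big\{\int d_Y(y,S)\,d\mu(y)\;:\;S\subseteq Y,\ 1\le|S|\le K\Big\}. \]
Informally, $\mu$ is \emph{tight} if $t_K(\mu)$ is small for a moderate $K$. Since $d_Y(\cdot,S)$ is $1$-Lipschitz,
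\begin{equation}\label{eq:tLip}
|t_K(\mu)-t_K(\mu')|\le W(\mu,\mu').
\end{equation}

\subsection{Residues of rank two}

The following lemma says that if the averages of a family over the panels of a rank two residue are tight, then its average over the whole residue is tight, and two averaging steps almost reach it.

\begin{lemma}\label{lem:ranktwo}
Let $R$ be an $\{a,b\}$-residue of a $\lambda$-orthogonal system. Let $\nu$ be a family on $R$ whose measures are supported in a finite set $Z\subseteq Y$, and let $\alpha\ge\max\{1,\sep_{|Z|}(Y)\}$. Let $o\in Y$, $K\ge1$ and $0<\eta\le1$, and assume that $\lambda\le\eta^3/K^2$. Put
\[ M=\|W(\nu,o)\|_R,\qquad \tau=E_R\big(t_K(E_a\nu)+t_K(E_b\nu)\big),\qquad K'=2K^2/\eta^2 . \]
Then
\begin{enumerate}[label=(\roman*)]
\item $t_{K'}(E_R\nu)\le3\eta M+10\alpha\tau/\eta$,
\item $\|W(E_aE_b\nu,E_R\nu)\|_R\le9\eta M+20\alpha\tau/\eta$.
\end{enumerate}
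\end{lemma}

\begin{proof}
Write $r(C)=W(\nu(C),o)$, so that $\|r\|_R=M$. We round all the measures to one small set.

\emph{Lists.} For $l\in\{a,b\}$ and $C\in R$, choose a set $S_l(C)\subseteq Z$ that depends only on the $l$-panel of $C$, has at most $K$ elements, and satisfies
\[ \int d_Y(y,S_l(C))\,d(E_l\nu(C))(y)\le2\,t_K(E_l\nu(C)). \]
This is possible because replacing each point of a set $S$ by a nearest point of $Z$ at most doubles $d_Y(y,S)$ for $y\in Z$, and $Z$ has only finitely many subsets.

\emph{Cells.} Take the random partition of $Z$ from Lemma~\ref{lem:partition}. Let $m_l(C)$ be the integral of $d_Y(y,o)$, with respect to $\nu(C)$, over those $y$ whose cell misses $S_l(C)$. Such a $y$ is separated from a fixed nearest point of $S_l(C)$. So the expected value of $m_l(C)$ is at most $(5\alpha/\eta)\int d_Y(y,S_l(C))\,d\nu(C)$. Averaging over $R$, we can fix a partition for which
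\[ E_R(m_a+m_b)\le10\alpha\tau/\eta . \]

\emph{Heavy and light cells.} For a cell $P$, let $\chi_P^l$ be the indicator function of the set of chambers $C$ such that $S_l(C)$ meets $P$, and let $s_P^l=E_R\chi_P^l$. Then $E_l\chi_P^l=\chi_P^l$ and $\sum_Ps_P^l\le K$. Call $P$ \emph{heavy} if $s_P^a\ge\eta^2/K$, and \emph{light} otherwise. There are at most $K^2/\eta^2$ heavy cells.

Call a chamber $C$ \emph{bad} if some light cell meets both $S_a(C)$ and $S_b(C)$. By $\lambda$-orthogonality, the measure of the set of bad chambers is at most
\[ \sum_{P\text{ light}}\langle\chi_P^a,E_aE_b\chi_P^b\rangle\le\sum_{P\text{ light}}\Big(s_P^as_P^b+\lambda\sqrt{s_P^as_P^b}\Big)\le\eta^2+\lambda K\le2\eta^2 . \]

\emph{Rounding.} Let $\pi\colon Z\to Y$ send each heavy cell to one of its points, and each light cell to $o$. Put $\tilde\nu=\pi_*\nu$ and $h(C)=\int d_Y(y,\pi y)\,d\nu(C)$. We have $d_Y(y,\pi y)\le\eta\,d_Y(y,o)$ on heavy cells and $d_Y(y,\pi y)=d_Y(y,o)$ on light cells. Hence
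\[ W(\nu,\tilde\nu)\le h\le r\qquad\text{and}\qquad h\le\eta r+m_a+m_b+r\,\mathbf{1}_{\mathrm{bad}} . \]
By the Cauchy--Schwarz inequality,
\[ E_Rh\le\eta M+10\alpha\tau/\eta+\sqrt2\,\eta M\le3\eta M+10\alpha\tau/\eta . \]
The image of $\pi$ has at most $K^2/\eta^2+1\le K'$ points. So $t_{K'}(E_R\nu)\le E_Rh$, which proves (i).

For (ii), convexity of $W$ gives
\[ W(E_aE_b\nu,E_R\nu)\le E_aE_bh+W(E_aE_b\tilde\nu,E_R\tilde\nu)+E_Rh . \]
The first term has norm at most $E_Rh+\lambda\|h\|_R\le E_Rh+\eta M$. For $z\in\pi(Z)\setminus\{o\}$, put $\varphi_z(C)=d_Y(z,o)\,\tilde\nu(C)(z)$. Then $0\le\varphi_z\le W(\tilde\nu,o)\le2r$. By \eqref{eq:star}, the middle term has norm at most
\[ \sum_z\|(E_aE_b-E_R)\varphi_z\|_R\le\frac{K^2}{\eta^2}\cdot2\lambda M\le2\eta M . \]
The total is at most $2E_Rh+3\eta M$, as required.
\end{proof}

\subsection{Halving the energy}\label{sec:halving}

In this subsection $\Ch$ is a $\lambda$-orthogonal chamber system over a set $I$ of size $n$, its residues of rank two have at most $\Delta$ chambers, $\Gamma$ acts geometrically on it, $Y$ is a barycentric $\Gamma$-space, and
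\[ \alpha\ge\max\{2,\sep_{\Delta^n}(Y)\}. \]
For equivariant families put $\dist(\nu,\nu')=\|W(\nu,\nu')\|$. Convexity of $W$ and \eqref{eq:transport} give
\begin{equation}\label{eq:contraction}
\dist(E_l\nu,E_l\nu')\le\dist(\nu,\nu').
\end{equation}
The \emph{$J$-energy} of an equivariant map $g\colon\Ch\to Y$ is
\[ \En_J(g)=\max_{l\in J}\dist(g,E_lg). \]
It vanishes exactly when $g$ is constant on each $J$-residue.

\begin{definition}
A nonempty set $J\subseteq I$ has \emph{property $\mathrm{P}(B)$} if for every equivariant $g\colon\Ch\to Y$ there is an equivariant $g_J\colon\Ch\to Y$ that is constant on each $J$-residue and satisfies $\dist(g,g_J)\le B\,\En_J(g)$.
\end{definition}

\begin{proposition}\label{prop:halving}
There is $c_1=c_1(n)$ such that the following holds. Let $J\subseteq I$ with $|J|\ge2$, let $B\ge\max\{\alpha,n\}$, and suppose that $\lambda\le B^{-c_1}$. Assume that
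\begin{enumerate}[label=(\alph*)]
\item every two-element subset of $J$ has property $\mathrm{P}(B)$;
\item for every equivariant $g\colon\Ch\to Y$ there is an equivariant $p\colon\Ch\to Y$ with
\[ \dist(g,p)\le B\,\En_J(g)\qquad\text{and}\qquad\|t_{(2m)^n}(E_lp)\|\le\frac{B\,\En_J(g)}{m} \]
for all $l\in J$ and all integers $m\ge1$.
\end{enumerate}
Then $J$ has property $\mathrm{P}(6B)$.
\end{proposition}

\begin{proof}
Write $J=\{l_1,\dots,l_s\}$. We first fix the parameters:
\[ \theta=\frac1{12B(100B)^2},\qquad\varepsilon_j=(100B)^2\,\theta^{2^{s-j}},\qquad K_0=(2\lceil1/\varepsilon_0\rceil)^n,\qquad K_{j+1}=\frac{2K_j^2}{\varepsilon_j}. \]
Thus $\varepsilon_{j+1}=100B\sqrt{\varepsilon_j}$ and $\varepsilon_0\le\dots\le\varepsilon_s=1/(12B)$. Since $B\ge2$, all the numbers $1/\varepsilon_j$ and $K_j$ with $j\le s$ are bounded by a power of $B$ whose exponent depends only on $n$. So we can choose $c_1$ such that $\lambda\le\varepsilon_j^{3/2}/K_j^2$ for all $j<s$.

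Let $g$ be equivariant, take $p$ from (b), and put $D=3B\,\En_J(g)$. Define equivariant families by
\[ \nu_0=p,\qquad\nu_j=E_{l_j}\nu_{j-1}\quad(1\le j\le s). \]
By \eqref{eq:contraction}, $\dist(\nu_j,g)\le\dist(\nu_{j-1},g)+\En_J(g)$. Together with (a), this gives
\begin{equation}\label{eq:D}
\dist(\nu_j,g)\le2B\,\En_J(g)\qquad\text{and}\qquad\dist(\nu_j,g_{\{a,b\}})\le D
\end{equation}
for all $j\le s$ and all distinct $a,b\in J$. We claim that
\begin{align}
\|t_{K_j}(E_l\nu_j)\|&\le\varepsilon_jD&&\text{for all }l\in J,\label{eq:tight}\\
\dist(E_l\nu_j,\nu_j)&\le\varepsilon_jD&&\text{for all }l\in\{l_1,\dots,l_j\}.\label{eq:inv}
\end{align}
For $j=0$ this follows from (b). Assume it for some $j<s$, and write $\nu=\nu_j$ and $a=l_{j+1}$, so that $\nu_{j+1}=E_a\nu$. For $l=a$, both statements for $j+1$ follow from $E_a^2=E_a$.

Let $b\in J\setminus\{a\}$. Each measure $\nu(C)$ has at most $\Delta^j$ atoms, so on an $\{a,b\}$-residue $R$ there are at most $\Delta^{j+1}\le\Delta^n$ atoms in total. Apply Lemma~\ref{lem:ranktwo} to each such $R$, with $K=K_j$, with $\eta=\sqrt{\varepsilon_j}$, and with $o$ the value of $g_{\{a,b\}}$ on $R$. The quantities $M$ and $\tau$ are then $\Gamma$-invariant functions on $\Ch$. By \eqref{eq:transport}, \eqref{eq:D} and \eqref{eq:tight}, they satisfy $\|M\|\le D$ and $\|\tau\|\le2\varepsilon_jD$. As $2\le\alpha\le B$, we obtain
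\[ \|t_{K_{j+1}}(E_{ab}\nu)\|\le22B\sqrt{\varepsilon_j}\,D,\qquad\dist(E_aE_b\nu,E_{ab}\nu)\le45B\sqrt{\varepsilon_j}\,D . \]
By symmetry, the second bound also holds for $E_bE_a\nu$. Now \eqref{eq:tLip} gives
\[ \|t_{K_{j+1}}(E_bE_a\nu)\|\le67B\sqrt{\varepsilon_j}\,D\le\varepsilon_{j+1}D . \]
If moreover $b\in\{l_1,\dots,l_j\}$, then \eqref{eq:contraction} and \eqref{eq:inv} give
\[ \dist(E_bE_a\nu,E_a\nu)\le\dist(E_bE_a\nu,E_aE_b\nu)+\dist(E_b\nu,\nu)\le\big(90B\sqrt{\varepsilon_j}+\varepsilon_j\big)D\le\varepsilon_{j+1}D . \]
This proves the claim.

Put $g'=\beta\circ\nu_s$. For $l\in J$, let $\varphi=W(\nu_s,E_l\nu_s)$. If $C\sim_lC'$, then $d_Y(g'(C),g'(C'))\le\varphi(C)+\varphi(C')$. So $W(g',E_lg')\le\varphi+E_l\varphi$. From \eqref{eq:inv} and \eqref{eq:D} we conclude that
\[ \En_J(g')\le2\varepsilon_sD=\tfrac12\,\En_J(g),\qquad\dist(g',g)\le\dist(\nu_s,g)\le3B\,\En_J(g). \]
Iterating $g\mapsto g'$ gives a Cauchy sequence. It converges pointwise, because $Y$ is complete and there are finitely many orbits. The limit $g_J$ is equivariant, has $J$-energy zero, and satisfies $\dist(g,g_J)\le6B\,\En_J(g)$.
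\end{proof}

\section{Main theorem}\label{sec:main}

Throughout this section $2\le d<n$, and $\Ch$ is a connected $\lambda$-orthogonal chamber system over a set $I$ of size $n$. We assume that its residues of rank at most $d$ have at most $\Delta$ chambers, where $\Delta\ge2$.

\begin{theorem}\label{thm:main}
There is a constant $c_2=c_2(n)$ such that the following holds whenever $\alpha\ge2$ and $\lambda\le\alpha^{-c_2}$.
\begin{enumerate}
\item Let $\Gamma$ act geometrically on $\Ch$. Let $Y$ be a barycentric $\Gamma$-space of dimension at most $d-1$ with $\sep_{\Delta^n}(Y)\le\alpha$. Then $\Gamma$ has a fixed point in $Y$. More precisely, for every equivariant $g\colon\Ch\to Y$ there is a fixed point $y$ with
\begin{equation}\label{eq:poincare}
\dist(g,y)\le\alpha^{c_2}\,\En_I(g).
\end{equation}
\item Suppose that $\Ch$ is finite, that $n=d+1$ and that $\alpha\ge C_0\,n\log\Delta$. Let $Y$ be a complete CAT(0) space of dimension at most $d$, and take $\Gamma$ trivial. Then for every $g\colon\Ch\to Y$ there is $y\in Y$ satisfying \eqref{eq:poincare}.
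\end{enumerate}
\end{theorem}

We treat the finite residues in Section~\ref{sec:finite}, prove part~1 in Section~\ref{sec:KKM} and prove part~2 in Section~\ref{sec:cone}. We may assume that $(n-1)\lambda\le\frac12$, so that Lemma~\ref{lem:gap} applies to every finite residue.

\subsection{Residues of small rank}\label{sec:finite}

\begin{proposition}\label{prop:finite}
Let $\Gamma$ act geometrically on $\Ch$, and let $Y$ be a barycentric $\Gamma$-space of any dimension with $\sep_{\Delta}(Y)\le\alpha$. Then every $J\subseteq I$ with $1\le|J|\le d$ has property $\mathrm{P}(12n\alpha)$.
\end{proposition}

\begin{proof}
Let $g$ be equivariant, and put $g_J=\beta\circ E_Jg$ and $e_l=W(g,E_lg)$. Fix a $J$-residue $R$ and put $\sigma^2=\sum_{l\in J}\|e_l\|_R^2$. We show that
\begin{equation}\label{eq:local}
\|d_Y(g,g_J)\|_R\le12\alpha\sqrt n\,\sigma .
\end{equation}
If $\sigma=0$, then $g$ is constant on $R$ and there is nothing to prove. Otherwise partition $g(R)$ randomly at scale $\rho=4\alpha\sqrt n\,\sigma$. For a cell $P$, let $\chi_P$ be the indicator function of $g^{-1}(P)$ on $R$.

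The sum $\sum_P\|\chi_P-E_l\chi_P\|_R^2$ is the probability that a random chamber of $R$ and a random chamber of its $l$-panel are mapped to different cells. Its expected value over the partition is at most $\alpha\,E_R(e_l)/\rho$. So, by Lemma~\ref{lem:gap}, some partition satisfies
\[ 1-\sum_P(E_R\chi_P)^2=\sum_P\Var_R\chi_P\le\frac{2\alpha\sqrt n\,\sigma}{\rho}=\frac12 . \]
One of its cells therefore has $E_R\chi_P\ge\frac12$. Choose $o$ in this cell and put $\varphi=d_Y(g,o)$. Then $|\varphi-E_l\varphi|\le e_l$, so $\Var_R\varphi\le2\sigma^2$ by Lemma~\ref{lem:gap}. Since $\varphi\le\rho$ on at least half of $R$, it follows that $E_R\varphi\le\rho+2\sigma$. Hence $\|\varphi\|_R\le\rho+4\sigma\le6\alpha\sqrt n\,\sigma$. On $R$ we have $d_Y(g,g_J)\le W(g,E_Rg)\le\varphi+E_R\varphi$, which gives \eqref{eq:local}.

Regarded as an invariant function on $\Ch$, $\sigma$ has norm at most $\sqrt n\,\En_J(g)$ by \eqref{eq:transport}. So \eqref{eq:local} implies $\dist(g,g_J)\le12n\alpha\,\En_J(g)$.
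\end{proof}

\subsection{Fixed points}\label{sec:KKM}

Let $J\subseteq I$, and suppose that $J\setminus\{i\}$ has property $\mathrm{P}(A)$ for every $i\in J$. Given an equivariant map $g$, put $f_i=g_{J\setminus\{i\}}$ and define
\[ \phi_C\colon\Sigma_J\to Y,\quad\phi_C(t)=\beta\Big(\sum_{i\in J}t_i\,\delta_{f_i(C)}\Big),\qquad u(C)=\sum_{i\in J}d_Y(g(C),f_i(C)). \]

\begin{lemma}\label{lem:simplex}
The maps $\phi_C$ are continuous, and $\phi_{\gamma C}=\gamma\phi_C$ for $\gamma\in\Gamma$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $d_Y(\phi_C(t),g(C))\le u(C)$ for all $t$, and $\|u\|\le nA\,\En_J(g)$;
\item if $C\sim_lC'$ with $l\in J$, then $\phi_C$ and $\phi_{C'}$ agree on $\partial_l\Sigma_J$;
\item for each integer $m\ge1$, the set $\phi_C(\partial_l\Sigma_J)$ is covered by $(2m)^{n-1}$ closed balls of radius $u(C)/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equivariance and (i) follow from the definitions. For (ii), note that $f_i$ is constant on $l$-panels when $i\ne l$. By \eqref{eq:star} with $o=g(C)$,
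\[ d_Y(\phi_C(t),\phi_C(t'))\le u(C)\max_i|t_i-t_i'|, \]
which gives continuity. Every point of $\partial_l\Sigma_J$ is within $1/m$, in each coordinate, of a point of $\partial_l\Sigma_J$ with coordinates in $\frac1m\mathbb{Z}$. There are at most $(m+1)^{n-1}$ such points, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Put $A_s=12n\alpha\,(6n)^{s-d}$ for $d\le s\le n$. As $\alpha\ge2$, we can choose $c_2$ such that $\alpha^{c_2}\ge A_n$ and $\alpha^{c_2}\ge A_n^{c_1}$. We show by induction on $s$ that every $J\subseteq I$ of size $s$ has property $\mathrm{P}(A_s)$. The case $s=d$ is Proposition~\ref{prop:finite}.

Let $|J|=s>d$, and put $B=nA_{s-1}$. We check the hypotheses of Proposition~\ref{prop:halving}. Condition (a) holds by Proposition~\ref{prop:finite}, because $d\ge2$.

For (b), let $g$ be equivariant and form the maps $\phi_C$. Since $\dim Y\le d-1\le s-2$, Lemma~\ref{lem:KKM} gives a point
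\[ p(C)\in\bigcap_{l\in J}\phi_C(\partial_l\Sigma_J). \]
The stabilizer of $C$ fixes the image of $\phi_C$ pointwise. So we can choose $p$ on orbit representatives and extend it equivariantly. By Lemma~\ref{lem:simplex}(i), $\dist(g,p)\le\|u\|\le B\,\En_J(g)$. By (ii), the measure $E_lp(C)$ is supported in $\phi_C(\partial_l\Sigma_J)$. So (iii) gives $t_{(2m)^n}(E_lp(C))\le u(C)/m$. This proves (b), and hence $J$ has property $\mathrm{P}(6B)=\mathrm{P}(A_s)$.

For $J=I$, the map $g_I$ is constant because $\Ch$ is connected. Its value is a fixed point satisfying \eqref{eq:poincare}. It remains to note that equivariant maps exist: send each orbit representative $C$ to the barycentre of the uniform measure on an orbit of the finite group $\Gamma_C$.
\end{proof}

\subsection{One more dimension for finite systems}\label{sec:cone}

For a finite system we can pass to a tangent cone. The radial coordinate is a real function, so Lemma~\ref{lem:gap} controls it, and only the remaining $d-1$ dimensions need the KKM lemma.

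\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
We use the standard facts on tangent cones in \cite[Chapter II.3]{BH}. Let $o$ be the barycentre of the distribution of $g$. Let $T$ be the Euclidean cone over the completed space of directions at $o$, with apex $0$, and write $|y|=d_T(y,0)$. The space $T$ is complete and CAT(0). The map $\log_o\colon Y\to T$ is $1$-Lipschitz, and $|\log_oy|=d_Y(y,o)$.

By the first variation formula at the minimizer $o$, we have $\EE\big(|\log_og|\cos\angle(\log_og,\xi)\big)\le0$ for every direction $\xi$. Hence $\dist(\log_og,z)\ge\dist(g,o)$ for every $z\in T$. Also $\En_I(\log_og)\le\En_I(g)$. So it suffices to prove \eqref{eq:poincare} for maps into $T$.

By \eqref{eq:Bartal}, $\sep_{\Delta^n}(T)\le\alpha$. We apply Proposition~\ref{prop:halving} to $T$, with $J=I$ and $B=48n^2\alpha$, enlarging $c_2$ so that $\alpha^{c_2}\ge\max\{6B,B^{c_1}\}$. By Proposition~\ref{prop:finite}, every proper nonempty subset of $I$ has property $\mathrm{P}(12n\alpha)$. In particular (a) holds.

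To prove (b), let $g\colon\Ch\to T$ be any map and form $\phi_C$ and $u$ as above. Then $\|u\|\le12n^2\alpha\,\En_I(g)$. Put $r=\EE|g|$ and $v=\big||g|-r\big|$. Lemma~\ref{lem:gap}, applied to all of $\Ch$, gives $\|v\|\le\sqrt{2n}\,\En_I(g)$. If $r=0$, then $g$ is constant and we take $p=g$. So let $r>0$.

Let $T'=\{y:|y|\ge r/2\}$, and let $\psi$ be the radial projection of $T'$ onto the sphere $\{|y|=r\}$. The formula
\[ d_T(y,y')^2=(|y|-|y'|)^2+4|y||y'|\sin^2\tfrac12\angle(y,y') \]
shows that $\psi$ is $2$-Lipschitz. The sphere is homeomorphic to the space of directions, so its dimension is at most $d-1=n-2$. Define $p$ as follows.
\begin{itemize}
\item If $\phi_C(\Sigma_I)\subseteq T'$, use Lemma~\ref{lem:KKM} to choose $p(C)\in\bigcap_{l\in I}\psi\phi_C(\partial_l\Sigma_I)$.
\item Otherwise put $p(C)=0$.
\end{itemize}
In the first case $p(C)=\psi(y)$ for some $y$ within $u(C)$ of $g(C)$, and $d_T(\psi y,y)=\big||y|-r\big|\le v(C)+u(C)$. In the second case some $y$ within $u(C)$ of $g(C)$ has $|y|<r/2$. Then $r/2\le r-|y|\le v(C)+u(C)$ and $|g(C)|\le r/2+u(C)$. In both cases $d_T(p,g)\le v+2u$, so $\dist(g,p)\le B\,\En_I(g)$.

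By Lemma~\ref{lem:simplex}(ii), the measure $E_lp(C)$ is supported in $\{0\}\cup\psi\big(T'\cap\phi_C(\partial_l\Sigma_I)\big)$. By Lemma~\ref{lem:simplex}(iii), this set is covered by $1+(2m)^{n-1}\le(2m)^n$ sets of diameter at most $4u(C)/m$. Hence
\[ \|t_{(2m)^n}(E_lp)\|\le\frac{4\|u\|}{m}\le\frac{B\,\En_I(g)}{m}. \]
This proves (b). So $I$ has property $\mathrm{P}(6B)$, which is \eqref{eq:poincare} for $T$.
\end{proof}

\subsection{Simplicial complexes and KMS groups}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Use the chamber system of Lemma~\ref{lem:dictionary}, with $n=d+1$ and $\alpha=\max\{2,C_0n\log(d!\,\Delta)\}$. Since $\log\Delta\ge2$, the number $\alpha$ is at most a power of $\log\Delta$ whose exponent depends only on $d$. By \eqref{eq:Bartal}, Theorem~\ref{thm:main} therefore applies once $c$ is large.

In part 1, a finite index subgroup of $\Gamma$ fixes a point. So $\Gamma$ has a finite orbit, and it fixes the barycentre of that orbit.

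In part 2, let $\omega^2$ be the mean of $d_Y(f(u),f(v))^2$ over the edges. For a random chamber $(x_0,\dots,x_d)$ and $i\ne j$,
\[ \|d_Y(f(x_i),f(x_j))\|^2\le\binom{d+1}2\omega^2\le d^2\omega^2. \]
Put $g(x_0,\dots,x_d)=f(x_0)$. This map is constant on $l$-panels for $l\ne0$. As $x_1$ is constant on $0$-panels, we get $\En_I(g)\le2d\omega$. Theorem~\ref{thm:main} now gives $y\in Y$ with $\|d_Y(f(x_i),y)\|\le(2\alpha^{c_2}+1)d\omega$ for all $i$. The triangle inequality through $y$ gives the claimed inequality, after enlarging $c$.

Sharpness is proved in Section~\ref{sec:sharp}.
\end{proof}

The KMS group $\mathcal{U}_A(\F_q)$ is generated by subgroups $U_i\cong(\F_q,+)$, $i\in I$. We use the following facts from \cite[Sections 3.1, 4.2 and 4.3]{GVB}, valid for $q\ge4$. For spherical $J$, the group $U_J=\langle U_j:j\in J\rangle$ has order $q^\ell$, where $\ell$ is the number of positive roots of type $J$. For $i\ne j$, the coset graph of $U_{\{i,j\}}$ with respect to $U_i$ and $U_j$ has second eigenvalue at most $\sqrt{3/q}$.

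\begin{proof}[Proof of Corollary~\ref{cor:C}]
Take $\Ch=\mathcal{U}_A(\F_q)$, with constant weight and with the left cosets of $U_l$ as $l$-panels. This system is connected and $\sqrt{3/q}$-orthogonal, and every finite index subgroup acts geometrically on it. Its $J$-residues are the left cosets of $U_J$. A finite root system of rank at most $d$ has at most $2d^2$ positive roots, so we may take $\Delta=q^{2d^2}$. Then \eqref{eq:Bartal} allows $\alpha=O_n(\log q)$, and $\sqrt{3/q}\le\alpha^{-c_2}$ for large $q$. The first assertion now follows from Theorem~\ref{thm:main}.

The complexes in the second assertion are partite $\sqrt{3/q}$-HDXs of degree at most $q^{2d^2}$, so Theorem~\ref{thm:A} applies to them.
\end{proof}

\section{Linear representations}\label{sec:linear}

In part 1 of Theorem~\ref{thm:main}, the number $\Delta$ occurs only through $\sep_{\Delta^n}(Y)$. For buildings of general linear groups this quantity is bounded in terms of the dimension alone.

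\subsection{Partitions of buildings}

The following lemma is an explicit case of results of Lang and Schlichenmaier \cite{LS} and of Naor and Silberman \cite{NS}. We include a proof because we need a constant that is independent of the field.

\begin{lemma}\label{lem:building}
Let $k$ be a non-archimedean local field and let $Y$ be the Bruhat--Tits building of $\PGL_d(k)$. Then $\sep_N(Y)\le6d^{5/2}$ for all $N$.
\end{lemma}

\begin{proof}
We use the description of $Y$ by ultrametric norms on $k^d$ \cite{GI}. For two such norms put $\delta(x,y)=\sup_{v\ne0}|\log x(v)-\log y(v)|$. Let $e_1,\dots,e_d$ be the standard basis. For each norm $x$, choose a vector $u_i$ of least norm in $e_i+\operatorname{span}(e_1,\dots,e_{i-1})$, and put $a_i(x)=\log x(u_i)$. Then
\[ x\Big(\sum_ic_iu_i\Big)=\max_i|c_i|e^{a_i(x)}\qquad\text{and}\qquad|a_i(x)-a_i(y)|\le\delta(x,y). \]
We identify $Y$ with the set of norms satisfying $\sum_ia_i(x)=0$. Any two norms are diagonal in a common basis, so $\delta\le d_Y\le\sqrt d\,\delta$ on $Y$.

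Fix $\rho>0$ and tile $\R^d$ by a uniformly random translate of the grid of cubes $z+[0,\rho)^d$. If $a(x)$ lies in the cube with corner $z$, put $b_i=z_i+3\rho i$ and define a norm $\hat x$ by
\[ \hat x\Big(\sum_ic_iu_i\Big)=\max_i|c_i|e^{b_i}. \]
Partition $Y$ according to the pair $(z,\hat x)$. Since $\delta(x,\hat x)\le3d\rho$, the cells have diameter at most $6d^{3/2}\rho$ in $d_Y$.

Suppose that $\delta(x,y)\le\rho$ and that $a(x)$ and $a(y)$ lie in the same cube. We claim that $\hat x=\hat y$. Write the basis chosen for $y$ as $u_j'=u_j+\sum_{i<j}c_{ij}u_i$. For $i<j$,
\[ |c_{ij}|e^{a_i(x)}\le x(u_j')\le e^{\rho+a_j(y)}\le e^{2\rho+a_j(x)}\qquad\text{and}\qquad b_j-a_j(x)\ge b_i-a_i(x)+2\rho. \]
Hence $|c_{ij}|e^{b_i}\le e^{b_j}$, and so $\hat x(u_j')\le e^{b_j}$ for all $j$. This gives $\hat x\le\hat y$, and the claim follows by symmetry.

Thus $x$ and $y$ are separated with probability at most $d\,\delta(x,y)/\rho$. The same bound is trivial when $\delta(x,y)>\rho$. Comparing it with the diameter of the cells proves the lemma.
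\end{proof}

\subsection{Finiteness of the image}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $X$ be the complex. Choose $\lambda_d\le(6d^{5/2})^{-c_2(d+1)}$ with $\lambda_d<1/d$. The group $\Gamma$ is finitely generated, since it acts geometrically on a connected complex of finite degree.

By Oppenheim's trickling down theorem \cite{Oppenheim}, the vertex links of $X$ have second eigenvalue at most $\lambda_d/(1-(d-2)\lambda_d)<\frac12$. Under this condition, every action of $\Gamma$ on a Hilbert space or a Hadamard manifold has a fixed point \cite[Theorem 2]{IN}. So $\Gamma$ has property (T), and every homomorphism $\Gamma\to\PGL_d(\mathbb{C})$ has relatively compact image.

The same holds for $\PGL_d(k)$ when $k$ is a non-archimedean local field. Indeed, the building has dimension $d-1$ and compact point stabilizers. By Lemmas~\ref{lem:dictionary} and~\ref{lem:building} and Theorem~\ref{thm:main}, a finite index subgroup of $\Gamma$ fixes a point in it.

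Now let $\Lambda$ be the image of $\Gamma$ in $\PGL_d(F)$, viewed as a linear group through its conjugation action on matrices. We may assume that $F$ is a finitely generated field. Suppose that an element of $\Lambda$ has an eigenvalue $\mu$ that is not a root of unity. By \cite[Lemma 4.1]{Tits}, $F(\mu)$ embeds in a local field in which $|\mu|\ne1$. This contradicts relative compactness.

So all eigenvalues are roots of unity. They have bounded degree over $F$, hence there are only finitely many of them. On each composition factor over $\overline F$, the group $\Lambda$ therefore has finitely many traces, and by Burnside's trace argument it acts through a finite group. Thus $\Lambda$ is virtually unipotent. It is amenable and has property (T), so it is finite. It follows that an image of $\Gamma$ in $\GL_d(F)$ is virtually scalar, and it is finite for the same reason.

Finally, suppose that there were representations $\rho_j$, over fields $F_j$, whose images have orders tending to infinity. Their ultraproduct is a representation of the same kind over a field, so its kernel $N$ has finite index and is finitely generated. The generators of $N$ lie in $\ker\rho_j$ for infinitely many $j$. For these $j$ we have $|\rho_j(\Gamma)|\le[\Gamma:N]$, a contradiction.
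\end{proof}

\section{Sharpness and comparison}\label{sec:comparison}

\subsection{The dimension bounds}\label{sec:sharp}

Let $\mathcal{B}$ be the building of $\PGL_{d+1}(\mathbb{Q}_p)$. It is a partite $p^{-1/2}$-HDX of dimension $d$ and degree at most $(2p)^{d(d+1)/2}$. So it satisfies the hypothesis of Theorem~\ref{thm:A} for large $p$. A torsion-free, type-preserving cocompact lattice $\Gamma$ acts geometrically on $\mathcal{B}$, and $\mathcal{B}$ is itself a CAT(0) space of dimension $d$ in which $\Gamma$ has no fixed point. Hence part 1 fails in dimension $d$.

For part 2 we use the cone construction of Gromov \cite{Gromov03} and Kondo \cite{Kondo}. By residual finiteness there are finite index subgroups $\Gamma_j\le\Gamma$ such that the injectivity radius $r_j$ of $X_j=\Gamma_j\backslash\mathcal{B}$ tends to infinity. For large $j$, the complex $X_j$ is simplicial and has the same links as $\mathcal{B}$. After scaling by $\pi/r_j$ it is locally CAT(0) and has no closed geodesic shorter than $2\pi$, so it is CAT(1). The Euclidean cone $Y_j$ over it is then a complete CAT(0) space of dimension $d+1$ \cite[II.4.16 and II.3.14]{BH}.

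Map the vertices of $X_j$ to the unit sphere of $Y_j$. Adjacent vertices have images at distance $O(1/r_j)$. All balls of radius $r_j/4$ around vertices of $X_j$ contain the same number of vertices, and two of these balls are disjoint. So with probability at least $\frac12$, two independent vertices are mapped to directions at angle at least $\pi/4$. Hence part 2 fails in dimension $d+1$, with any constant.

\subsection{Comparison to earlier results}

The spectral criteria of \cite{Wang,Gromov03,IN} allow targets of infinite dimension, but they require a nonlinear spectral gap of the links in the tangent cones of the target. Theorem~\ref{thm:A} assumes only the ordinary spectral gap and a bound on the dimension. For a KMS group itself, the fixed point property in Corollary~\ref{cor:C} follows from Helly's theorem as in \cite{Farb}. The new content there is that it holds for every subgroup of finite index.

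For lattices, Fr\k{a}czyk and Lowe \cite{FL} obtained $\mathrm{FA}_n$ in certain cocompact cases from minimal submanifolds. Bader, Bader, Bader and Sauer \cite{BBBS} proved Farb's conjecture using cohomology with $L^1$-coefficients; see also \cite{BS}. Their theorem covers acyclic simplicial complexes with no curvature assumption, which ours does not. Ours covers targets that are not complexes, and it needs no ambient group.

Kondo \cite{Kondo} showed that expander graphs of large girth fail to be expanders with respect to the class of two-dimensional CAT(0) spaces. Mendel and Naor \cite{MN} constructed expanders with respect to a CAT(0) space built from cones over random graphs, and asked for expanders with respect to all CAT(0) spaces; see also \cite{EMN}. We do not answer that question. Part 2 of Theorem~\ref{thm:A} shows that each additional dimension of spectral expansion gives exactly one more dimension of CAT(0) expansion. Finiteness of linear images in bounded dimension, as in Theorem~\ref{thm:B}, was known for random groups by other methods \cite{KL}.

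Several ingredients of the proof have earlier origins. Almost orthogonal projections come from \cite{DJ,EJ,Kassabov}. Random partitions were used for nonlinear Poincar\'e inequalities in \cite{NS}, and Proposition~\ref{prop:finite} is an inequality of that type. Partitions at a scale proportional to the distance from a given set appear in \cite{LN}. The division into heavy and light cells is in the spirit of \cite{KKL}, and the link between expansion and the fibres of continuous maps goes back to Gromov \cite{Gromov10}.

\subsection{Generalisation}

Part 1 of Theorem~\ref{thm:main} uses the curvature of the target only through the barycentre map. So part 1 of Theorem~\ref{thm:A} and the first assertion of Corollary~\ref{cor:C} hold, with the same proofs, for all barycentric spaces of dimension less than $d$. This includes complete Busemann spaces.

Two restrictions remain. First, we do not know whether the condition $\lambda\le(\log\Delta)^{-c}$ in part 1 of Theorem~\ref{thm:A} can be replaced by a bound depending only on $d$. Theorem~\ref{thm:main} gives this for every class of targets on which $\sep_N$ is uniformly bounded. Second, our proof does not cover one-sided expanders that are not partite, because their averaging operators need not almost commute.

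\end{document}
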